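\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\newtheorem{example}{Example}[section]
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\G}{G^{(*)}}
\newcommand{\Gp}{G^{(*)}_{p.r.c.}}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\inj}{\mathrm{inj}}
\newcommand{\bxi}{\boldsymbol{\xi}}
\DeclareMathOperator{\Log}{Log}

\begin{document}

\title{The Signature of a Rough Path: Sharp Uniqueness and the Range}
\author{Claude}
\date{Autonomous unpublished manuscript}
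\maketitle

\begin{abstract}
Boedihardjo, Geng, Lyons and Yang showed that a weakly geometric rough path with trivial signature is tree-like. We find the exact regularity at which this stops being true: finite $p$-variation can be replaced by a modulus of continuity $o(1/\log(1/h))$, but not by $O(1/\log(1/h))$. We also determine the range of the signature on bounded variation paths in any Banach space. A group-like series $g$ is such a signature if and only if $\limsup_n(n!\|g_n\|)^{1/n}$ is finite. For every weakly geometric rough path with signature $g$, this number is the length, finite or not, of the reduced path. No slower rate of decay forces $g$ to be the signature of a rough path.
\end{abstract}

\section{Introduction}

The signature of a bounded variation path $\gamma:[0,T]\to V$ in a Banach space is the series
\[
S(\gamma)=\one+\sum_{n\ge1}\int_{0<t_1<\dots<t_n<T}\dd\gamma_{t_1}\otimes\dots\otimes\dd\gamma_{t_n},
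\]
which goes back to K.T. Chen \cite{Chen}. Hambly and Lyons \cite{HL} identified the kernel of $S$ in finite dimensions as the set of tree-like paths. Boedihardjo, Geng, Lyons and Yang \cite{BGLY} did the same for weakly geometric $p$-rough paths in a Banach space, for every finite $p$. These results leave two questions:
\begin{quotation}
\noindent\textit{How rough can a path be and still be determined by its signature? Which tensor series are signatures?}
\end{quotation}

On the first question, finite $p$-variation is the weakest hypothesis that we know to have been treated. Schachermayer, Teichmann and Tissot-Daguette \cite{STT} have given a short proof of uniqueness by winding numbers, and they note that it extends to rough paths. Some regularity is to be expected, since tree-like equivalence of merely continuous paths is not transitive \cite{BCFK}.

The second question is listed as open, already for bounded variation paths, in \cite{Boe}. Le Donne and Z\"ust \cite{LZ} describe the signatures of such paths in finite dimensions as the group-like series whose truncations have bounded Carnot--Carath\'eodory norms. These norms are themselves defined by minimising over paths. In terms of the tensors $g_n=\pi_n(g)$ of a series $g$, the obvious necessary condition is the finiteness of
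\begin{equation}\label{eq:ell}
\ell(g)=\limsup_{n\to\infty}\big(n!\,\|g_n\|\big)^{1/n}.
\end{equation}
The length conjecture states that $\ell(S(\gamma))$ is the length of the reduced path of $\gamma$. After the work in \cite{HL,CLN,BG}, it was recently proved by Medwed \cite{Med} for bounded variation paths in any Banach space. That theorem starts from a path of bounded variation, so it does not decide whether such a path exists.

To go beyond finite $p$-variation we must give the path all of its levels, because no truncation need determine the others. As in \cite{BGLY}, let $\G$ be the group of group-like series, and let $\Gp$ be the subgroup of those at finite distance from $\one$ for
\begin{equation}\label{eq:d}
d(g,h)=\sup_{n\ge1}\|\pi_n(g^{-1}h)\|^{1/n}.
\end{equation}
By Lyons' extension theorem, a weakly geometric $p$-rough path is, up to translation, the same thing as a continuous path $X:[0,T]\to\Gp$ of finite $p$-variation. Its signature is $X_0^{-1}X_T$. We use the word signature for $X_0^{-1}X_T$ whatever the regularity of $X$. Following \cite{BGLY}, a continuous path $X$ is \emph{tree-like} if $X=\psi\circ\phi$, where $\phi$ is a continuous loop in an $\R$-tree and $\psi$ is any map on that tree.

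\begin{defn}\label{def:sub}
Let $N(K,\eps)$ be the least number of sets of diameter at most $\eps$ that cover a compact set $K$. A continuous path $X:[0,T]\to\Gp$ is \emph{subexponential} if
\[
\liminf_{\eps\to0}\ \eps\log N\big(X([0,T]),\eps\big)=0 .
\]
\end{defn}

A \emph{gauge} is a continuous, strictly increasing function $\vartheta$ on $[0,\infty)$ with $\vartheta(0)=0$. A path $X$ has finite $\vartheta$-variation if the sums $\sum_i\vartheta(d(X_{t_i},X_{t_{i+1}}))$ are bounded over all partitions. In all our theorems, $V$ is a real Banach space whose tensor powers carry reasonable norms (Section \ref{sec:setting}).

\begin{thm}\label{thm:unique}
\textup{(i)} A subexponential path has trivial signature if and only if it is tree-like.

\textup{(ii)} Let $\dim V\ge2$ and let $\vartheta$ be a gauge. The equivalence in \textup{(i)} holds for all continuous paths in $\Gp$ of finite $\vartheta$-variation if and only if
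\begin{equation}\label{eq:gauge}
\liminf_{\eps\to0}\ \eps\log\frac1{\vartheta(\eps)}=0 .
\end{equation}
\end{thm}

\begin{rem}
The gauge $\vartheta(\eps)=\eps^p$ gives the harder implication of \cite[Theorem 1.1]{BGLY}. In that case the covering numbers grow polynomially, whereas we allow $e^{o(1/\eps)}$. The other implication is immediate for paths in $\Gp$. For the truncated path it is proved in \cite[Section 3]{BGLY}, and we have nothing to add to it.
\end{rem}

\begin{rem}
A path with $d(X_s,X_t)=o(1/\log(1/|t-s|))$, uniformly as $|t-s|\to0$, is subexponential. Its first level can have infinite $p$-variation for every $p$ (Example \ref{ex:graph}). The counterexample in Section \ref{sec:critical} satisfies the same estimate with $O$ in place of $o$.
\end{rem}

Our second result is a theorem of Paley--Wiener type for the signature.

\begin{thm}\label{thm:range}
A series $g\in\G$ is the signature of a continuous bounded variation path in $V$ if and only if $\ell(g)<\infty$. In that case $\ell(g)$ is the least length of such a path.
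\end{thm}

We will see that the image of a subexponential path $X$ contains exactly one arc, possibly a single point, from $X_0$ to $X_T$. We call it the \emph{reduced path} of $X$; for rough paths this agrees with \cite{BGLY}. The two theorems combine into a quantitative form of uniqueness.

\begin{thm}\label{thm:length}
Let $X$ be a subexponential path, for instance a weakly geometric rough path, with signature $g$. Then $\ell(g)\in[0,\infty]$ is the length of the reduced path of $X$ in the metric $d$.
\end{thm}

\begin{rem}
For paths of bounded variation, Theorem \ref{thm:length} and the last sentence of Theorem \ref{thm:range} are due to Medwed \cite{Med}. Our proof is different and does not use his result. What is new is that factorial decay alone produces a rectifiable path.
\end{rem}

The signature of a $p$-rough path satisfies $\|g_n\|\le C^n/(n/p)!$, and for pure rough paths this rate reflects the roughness of the path \cite{BGS,LG}. One may therefore hope for analogues of Theorems \ref{thm:range} and \ref{thm:length} with $(n/p)!$ in place of $n!$. They are false, however slightly the decay is weakened.

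\begin{thm}\label{thm:slow}
Let $\dim V\ge2$ and $\omega_n\to\infty$. There are series $g\in\G$ of each of the following kinds with $n!\|g_n\|\le\omega_n^n$ for all large $n$.

\textup{(i)} The series $g$ is not the signature of any subexponential path. In particular it is not the signature of any weakly geometric rough path.

\textup{(ii)} For a prescribed $p>1$, the series $g$ is the signature of a reduced weakly geometric $p$-rough path whose first level has infinite $q$-variation for every $q<p$.
\end{thm}

We do not obtain a description of the signatures of $p$-rough paths for $p>1$. Theorem \ref{thm:slow} shows that one would need more than a rate of decay.

For Theorem \ref{thm:unique} we prove that every simple closed curve in $\Gp$ has covering numbers at least $e^{c/\eps}$. From \cite{BGLY} we take the idea of integrating $1$-forms along the path of signatures, and from \cite{STT} the use of a winding number. There is, however, no rough integral against $X$ in our setting. In its place we construct polynomials on the group whose increments over distances of order $1/k$ match those of a logarithm to within $2^{-k}$ (Section \ref{sec:primitive}). For Theorem \ref{thm:range} we develop $g$ into a unitary group. Bernstein's inequality for entire functions shows that the result can be reached, approximately, by a path of length about $\ell(g)$ (Section \ref{sec:bernstein}). Compactness then gives one path that serves for all developments (Section \ref{sec:path}). A determinant estimate removes any need for the approximation property of $V$ (Section \ref{sec:kernel}).

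\section{The group of signatures}

\subsection{Setting}\label{sec:setting}

We write $V^{\otimes n}$ for the completed tensor powers. Their norms are \emph{reasonable} if permutations of the factors are isometries and
\begin{equation}\label{eq:reasonable}
\|u\otimes v\|\le\|u\|\,\|v\|,\qquad \|f\otimes f'\|\le\|f\|\,\|f'\|
\end{equation}
for all tensors $u,v$ and all bounded functionals $f,f'$ on tensor powers. This is the setting of \cite{CLN,Med}, and it includes the projective, injective and Hilbert--Schmidt norms. In \cite{BGLY} the functional $f\otimes f'$ is only assumed to be bounded. Our statements involve all levels at once and need a normalisation: dividing the $n$-th norm by $n!$ preserves that weaker assumption but changes $d$ and $\ell$.

Let $\G$ consist of the exponentials of those series whose $n$-th term lies in the closure of the homogeneous Lie polynomials of degree $n$. It is closed under levelwise limits. A Lie polynomial involves only a finite-dimensional subspace of $V$. Chow's theorem (see \cite[Chapter 7]{FV}) therefore gives:
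\begin{equation}\label{eq:dense}
\text{signatures of piecewise linear paths are levelwise dense in }\G .
\end{equation}
So an identity between continuous functions of finitely many levels holds on $\G$ once it holds for these signatures. For example, $\pi_n(g^{-1})$ is $(-1)^n$ times $g_n$ with its factors reversed. It follows from this and \eqref{eq:reasonable} that $d$ is a left-invariant metric on $\Gp$. Each $\pi_n$ is continuous for $d$.

We use the extension theorem in the form of \cite[Proposition 2.1]{BGLY}; see also \cite{Lyons}. If $x$ is a weakly geometric $p$-rough path, there is exactly one continuous path $t\mapsto S(x)_{0,t}$ of finite $p$-variation in $\Gp$ that starts at $\one$ and whose truncation at level $\lfloor p\rfloor$ is $x_0^{-1}x_t$. We write $|\gamma|$ for the length of a bounded variation path $\gamma$. Then $n!\|\pi_nS(\gamma)\|\le|\gamma|^n$. Applying this on subintervals shows that $t\mapsto S(\gamma)_{0,t}$ has length $|\gamma|$ in the metric $d$.

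\begin{example}\label{ex:graph}
Let $a,b\in V$ be linearly independent unit vectors and let $w:[0,T]\to\R$ be continuous. Define $X_{s,t}$ by giving the word $a^{i_0}ba^{i_1}\cdots ba^{i_j}$ the coefficient
\begin{equation}\label{eq:graph}
\int_{s<t_1<\dots<t_j<t}\ \prod_{l=0}^j\frac{(w_{t_{l+1}}-w_{t_l})^{i_l}}{i_l!}\,\dd t_1\cdots\dd t_j,\qquad t_0=s,\ t_{j+1}=t .
\end{equation}
For piecewise linear $w$ this is the signature of $u\mapsto w_ua+ub$ over $[s,t]$. By uniform approximation, $X_t=X_{0,t}$ lies in $\G$ and $X_s^{-1}X_t=X_{s,t}$ for every $w$. Summing over words gives
\[
d(X_s,X_t)\le\operatorname{osc}_{[s,t]}w+(t-s).
\]
So $X$ has finite $p$-variation if $w$ does, and $X$ is subexponential if $w$ has modulus of continuity $o(1/\log(1/h))$.
\end{example}

\subsection{Polynomials on the group}

For $\mathbf t\in[0,1]^n$ with distinct coordinates, let $\nu(i)$ be the rank of $t_i$ among them, and let $P_{\mathbf t}$ be the isometry $v_1\otimes\dots\otimes v_n\mapsto v_{\nu(1)}\otimes\dots\otimes v_{\nu(n)}$. For $c\in L^1([0,1]^n)$ put
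\[
P_c=n!\int c(\mathbf t)P_{\mathbf t}\,\dd\mathbf t,\qquad\text{so that}\quad\|P_c\|\le n!\,\|c\|_{L^1}.
\]
Call $c$ an \emph{order function} if it depends only on the ranks. In that case
\begin{equation}\label{eq:order}
P_c\,\pi_nS(\gamma)=\int_{[0,1]^n}c(\mathbf t)\,\dd\gamma_{t_1}\otimes\dots\otimes\dd\gamma_{t_n}
\end{equation}
for piecewise linear $\gamma$ on $[0,1]$. Fubini's theorem and \eqref{eq:dense} give the shuffle identity in the form
\begin{equation}\label{eq:shuffle}
P_{c\otimes c'}\,g_{n+n'}=P_cg_n\otimes P_{c'}g_{n'}\qquad(g\in\G),
\end{equation}
for order functions $c$ and $c'$ of $n$ and $n'$ variables.

Let $\mathcal A$ be the space of finite sums $f=\sum_nf_n$, where $f_n$ is in the complexification of $(V^{\otimes n})^*$. We give $f_n$ the norm $\inf\sum_j|\lambda_j|\|\varphi_j\|$, taken over all ways of writing $f_n=\sum_j\lambda_j\varphi_j$ with $\lambda_j\in\C$ and $\varphi_j$ real. We regard $f$ as the function $f(g)=\sum_nf_n(g_n)$ on $\G$ and call it a \emph{polynomial}. Its degree is the largest $n$ with $f_n\ne0$. Differentiating $f(e^{t_1v_1}\cdots e^{t_nv_n})$ once in each $t_i$ at $0$ gives $f_n(v_1\otimes\dots\otimes v_n)$. So $f$ is determined by its values on signatures of piecewise linear paths.

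Let $\Delta_n=\{0<t_1<\dots<t_n<1\}$. If $f$ and $f'$ are homogeneous of degrees $n$ and $n'$, then by \eqref{eq:shuffle} their pointwise product is $(f\otimes f')\circ P_c$, with $c$ the indicator of $\Delta_n\times\Delta_{n'}$. For $n'\ge1$, define $I(f,f')$ in the same way, with $c$ restricted to the set where $t_{n+n'}$ is the largest coordinate. Put $I(f,1)=0$ and extend bilinearly. By \eqref{eq:order},
\begin{equation}\label{eq:I}
I(f,f')(S(\gamma))=\int_0^1f(S(\gamma)_{0,t})\,\dd f'(S(\gamma)_{0,t})
\end{equation}
for piecewise linear $\gamma$. For $g\in\G$ put $f^g(h)=f(gh)$. This is a polynomial of degree at most $\deg f$. For $r>0$ put
\[
\|f\|_r=\sum_n\frac{r^n}{n!}\|f_n\| .
\]

\begin{lem}\label{lem:algebra}
Let $f,f'\in\mathcal A$ and $g,h\in\G$.
\begin{enumerate}
\item Both $\|ff'\|_r$ and $\|I(f,f')\|_r$ are at most $\|f\|_r\|f'\|_r$.
\item $I(f,f')^g=I(f,f')(g)+I(f^g,f'^g)$.
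\item If $f(\one)=0$, then $I(f^{j-1},f)=f^j/j$ for $j\ge1$.
\item If $D\ge1$, $\deg f\le D$ and $d(\one,h)\le r/D$, then $|f(h)|\le\|f\|_r$.
\end{enumerate}
\end{lem}

\begin{proof}
In the definitions of both products, $\|P_c\|\le(n+n')!/(n!\,n'!)$. This gives 1. For piecewise linear paths, 2 follows by splitting the integral in \eqref{eq:I}, and 3 by evaluating it. The general case follows from \eqref{eq:dense}. Statement 4 holds because $n!\le D^n$ for $n\le D$.
\end{proof}

In particular, the completion $\mathcal A_r$ of $\mathcal A$ for $\|\cdot\|_r$ is a commutative Banach algebra, and $I$ extends to it continuously.

\section{Subexponential loops are tree-like}

\subsection{A polynomial that imitates the logarithm}\label{sec:primitive}

The form $\dd z/z$ is exponentially close, near the unit circle, to the polynomial form $(1-(1-z\bar z)^k)\,\dd z/z$. On the signature group the second form has a single-valued primitive. We write $\Log$ for the principal logarithm.

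\begin{lem}\label{lem:log}
Let $K\subset\Gp$ be compact. Let $z\in\mathcal A$ have degree $m\ge1$ and satisfy $|1-|z|^2|\le\frac14$ on $K$. There are $r>0$ and polynomials $F_1,F_2,\dots$ such that, whenever $g,g'\in K$ and $d(g,g')\le r/(2mk)$,
\[
\Big|\frac{z(g')}{z(g)}-1\Big|\le\frac1{12}\qquad\text{and}\qquad\Big|F_k(g')-F_k(g)-\Log\frac{z(g')}{z(g)}\Big|\le2^{-k}.
\]
\end{lem}

\begin{proof}
Put $q=1-z\bar z$ and
\[
F_k=I\big(\bar z\,(1+q+\dots+q^{k-1}),\,z\big).
\]
This polynomial has degree at most $2mk$. For $g\in K$ write $z^g=z(g)(1+w)$. The polynomial $w$ has no constant term and has degree at most $m$. Its components are bounded uniformly in $g\in K$. We can therefore fix $r>0$ such that $\|w\|_r\le\frac1{12}$ for all $g\in K$. Since $q^g=1-|z(g)|^2(1+w)(1+\bar w)$,
\[
\|q^g\|_r\le\tfrac14+\tfrac54\big(\tfrac16+\tfrac1{144}\big)<\tfrac12 .
\]
In $\mathcal A_r$ we have $z(g)\bar z^g=(1+w)^{-1}(1-q^g)$. By Lemma \ref{lem:algebra},
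\begin{align*}
F_k^g-F_k(g)&=I\big((1+w)^{-1}(1-(q^g)^k),\,w\big)\\
&=\sum_{j\ge1}\frac{(-1)^{j-1}}{j}w^j-I\big((1+w)^{-1}(q^g)^k,\,w\big).
\end{align*}
Hence
\[
H=F_k^g-F_k(g)-\sum_{j=1}^k\frac{(-1)^{j-1}}{j}w^j
\]
is a polynomial of degree at most $2mk$ with $\|H\|_r\le\frac1{11}(12^{-k}+2^{-k})$.

Now let $h=g^{-1}g'$. Statement 4 of Lemma \ref{lem:algebra} gives $|H(h)|\le\|H\|_r$ and $|w(h)|\le\frac1{12}$. Also $1+w(h)=z(g')/z(g)$. The $k$-th partial sum of the series for $\Log(1+w(h))$ has error at most $12^{-k}/11$. The total error is thus at most $\frac3{11}2^{-k}$.
\end{proof}

\subsection{The size of a simple closed curve}

\begin{prop}\label{prop:jordan}
For every simple closed curve $\Gamma\subset\Gp$ there is $c>0$ such that $N(\Gamma,\eps)\ge e^{c/\eps}$ for all small $\eps$.
\end{prop}

\begin{proof}
Let $\theta$ be a homeomorphism from $\Gamma$ to the unit circle in $\C$. The algebra $\mathcal A$ contains the constants, is closed under conjugation, and separates points by the Hahn--Banach theorem. The Stone--Weierstrass theorem gives $z\in\mathcal A$ with $|z-\theta|\le\frac1{10}$ on $\Gamma$. Then $z(\Gamma)$ winds once around $0$, and Lemma \ref{lem:log} applies with $K=\Gamma$. Let $\eps\le r/(2m)$, and put $k=\lfloor r/(2m\eps)\rfloor$ and $N=N(\Gamma,\eps)$.

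A \emph{cycle} is a sequence $y_0,\dots,y_n=y_0$ in $\Gamma$ with $d(y_{i-1},y_i)\le\eps$ for all $i$. Its \emph{index} is the integer
\[
\frac1{2\pi\mathrm i}\sum_{i=1}^n\Log\frac{z(y_i)}{z(y_{i-1})} .
\]
A fine enough subdivision of $\Gamma$ is a cycle of index $\pm1$. Take a cycle of non-zero index with $n$ as small as possible.

We claim that $n\le3N$. Otherwise some set of diameter at most $\eps$ contains $y_i$ for four values of $i$ modulo $n$. Two of these values, $i<j$, are not consecutive modulo $n$. Then $y_i,\dots,y_j,y_i$ and $y_0,\dots,y_i,y_j,\dots,y_n$ are shorter cycles, and their indices add up to the original index. One of them has non-zero index, which contradicts minimality.

The increments of $F_k$ around the cycle sum to zero. So Lemma \ref{lem:log} gives $2\pi\le n2^{-k}\le3N2^{-k}$. Therefore $N\ge2^{k+1}\ge2^{r/(2m\eps)}$.
\end{proof}

\subsection{Construction of the tree}

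\begin{proof}[Proof of Theorem \ref{thm:unique}(i)]
Let $X$ be subexponential and $K=X([0,T])$. By Proposition \ref{prop:jordan}, $K$ contains no simple closed curve. As a continuous image of an interval in a metric space, $K$ is arcwise connected and locally arcwise connected. It is therefore uniquely arcwise connected. Mayer and Oversteegen \cite{MO} proved that a metrisable, uniquely arcwise connected, locally arcwise connected space has a compatible metric that makes it an $\R$-tree. If $X_0=X_T$, take this tree, with $\phi=X$ and $\psi$ the inclusion. Conversely, a tree-like path has $X_0=X_T$ by definition.
\end{proof}

The proof shows that the reduced path is well defined. It also gives the following fact, on applying it to $X$ followed by $Y$ run backwards.

\begin{cor}\label{cor:same}
Let $X$ and $Y$ be continuous paths in $\Gp$ with the same initial point and the same final point. If the union $K$ of their images satisfies $\liminf_{\eps\to0}\eps\log N(K,\eps)=0$, then they have the same reduced path.
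\end{cor}

Suppose that $X$ has finite $\vartheta$-variation, with all the sums at most $M$. Cut $X$ each time it has moved a distance $\eps$ from the previous cut. There are at most $M/\vartheta(\eps)$ cuts, so
\begin{equation}\label{eq:cover}
N\big(X([0,T]),2\eps\big)\le1+M/\vartheta(\eps).
\end{equation}
Thus \eqref{eq:gauge} implies that $X$ is subexponential, which is one half of Theorem \ref{thm:unique}(ii). By \eqref{eq:cover}, Corollary \ref{cor:same} applies whenever one path is subexponential and the other has finite $p$-variation.

The larger class of paths has consequences for ordinary rough paths. Friz, Lyons and Seigal \cite{FLS} showed that a reduced rectifiable path with polynomial log-signature is a line. Boguslavskaya \cite{Bog} classified the entire log-signatures of rectifiable paths in finite dimensions. For rough paths we obtain the following.

\begin{cor}
Let $x$ be a weakly geometric $p$-rough path, $l=\log S(x)$ and $M(\lambda)=\sum_n\lambda^n\|l_n\|$. If $\liminf_{\lambda\to\infty}\lambda^{-1}\log(1+M(\lambda))=0$, then $l_n=0$ for $n>p$, and the reduced path of $x$ is $t\mapsto e^{tl}$, $0\le t\le1$.
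\end{cor}

\begin{proof}
Assume $l\ne0$, so that $Y_t=e^{tl}$ is injective. For $h\ge0$ we have $\sum_{n\ge1}\lambda^n\|\pi_ne^{hl}\|\le e^{hM(\lambda)}-1$. So $d(Y_s,Y_t)\le1/\lambda$ when $|t-s|M(\lambda)\le\log2$. Hence $Y$ is continuous and subexponential, and by Corollary \ref{cor:same} it is the reduced path of $x$.

A path in a tree first reaches the points of its reduced path in their order along that arc. So $Y$ has finite $p$-variation. If $l_n\neq0$, then $\pi_ne^{hl}=hl_n+O(h^2)$ gives $d(Y_t,Y_{t+h})\ge ch^{1/n}$ for small $h$. This forces $n\le p$.
\end{proof}

\subsection{The critical case}\label{sec:critical}

The example rests on the fact that $e^ae^be^{-a}$ is the exponential of a factorially decaying Lie series. The same fact is behind the role of conjugation in \cite{Bog}.

\begin{proof}[Proof of the remaining half of Theorem \ref{thm:unique}(ii)]
Suppose that \eqref{eq:gauge} fails. Then there is $\rho>0$ with $\vartheta(\eps)\le e^{-6\rho/\eps}$ for all small $\eps$. Take linearly independent $a,b\in V$ of norm $\rho$, and define a loop by
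\[
X_t=\begin{cases}
e^{ta},&0\le t\le1,\\
e^ae^{(t-1)b},&1\le t\le2,\\
e^ae^be^{-(t-2)a},&2\le t\le3,\\
e^ae^{(4-t)b}e^{-a},&3\le t\le4.
\end{cases}
\]
Its signature is $\one$. Its first level runs once around the parallelogram with vertices $0,a,a+b,b$, so $X$ is injective on $[0,4)$. In a factorisation $X=\psi\circ\phi$, the loop $\phi$ would be a simple closed curve in an $\R$-tree. So $X$ is not tree-like.

Let $s<t$ lie in one of the four intervals, with $h=t-s<1$. In the fourth interval $X_s^{-1}X_t=e^ae^{-hb}e^{-a}$, so for $n\ge1$
\[
\|\pi_n(X_s^{-1}X_t)\|\le\frac{\rho^n\big((2+h)^n-2^n\big)}{n!}\le\frac{h\,(3\rho)^n}{n!}.
\]
The last bound also holds in the other three intervals. Using $n!\ge(n/e)^n$ and $ye^{1-y}\le1$ with $y=\log(1/h)/n$, we obtain
\[
d(X_s,X_t)\le\sup_n\frac{3\rho\,e\,h^{1/n}}n\le\frac{3\rho}{\log(1/h)} .
\]
Hence $d(X_s,X_t)\le6\rho/\log(1/|t-s|)$ whenever $0<|t-s|<1$. It follows that $\vartheta(d(X_s,X_t))\le C|t-s|$ for all $s,t$. So $X$ is continuous and has finite $\vartheta$-variation.
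\end{proof}

\section{Series with factorial decay are signatures}

For a word $\bxi=(\xi_1,\dots,\xi_n)$ in $V^*$ and $u\in V^{\otimes n}$, write $u^{\bxi}=(\xi_1\otimes\dots\otimes\xi_n)(u)$. For a series $g$, write $g^{\bxi}=g_n^{\bxi}$. Let $\|u\|_\inj$ be the supremum of $|u^{\bxi}|$ over words with all $\|\xi_i\|\le1$. This seminorm is at most $\|u\|$. In this section we fix $g\in\G$ with $\ell(g)<\infty$ and put
\[
L=\limsup_{n\to\infty}\big(n!\,\|g_n\|_\inj\big)^{1/n}\le\ell(g).
\]

\subsection{Unitary developments and Bernstein's inequality}\label{sec:bernstein}

Let $B=\sum_j\xi_j(\cdot)B_j$ be a bounded real-linear map of finite rank from $V$ to a unital Banach algebra. The map $v_1\otimes\dots\otimes v_n\mapsto B(v_1)\cdots B(v_n)$ extends to a map $B^{(n)}$ on $V^{\otimes n}$ of norm at most $(\sum_j\|\xi_j\|\|B_j\|)^n$. So the \emph{development}
\[
g(B)=\sum_{n\ge0}B^{(n)}(g_n)
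\]
converges absolutely, and it is multiplicative in $g$. If each $B(v)$ is a skew-adjoint operator on a Hilbert space, the formula for $g^{-1}$ gives $g(B)^*=g^{-1}(B)$. Thus $g(B)$ is unitary. For matrix-valued maps $A$ and $A'$,
\begin{equation}\label{eq:tensor}
g(A\otimes1+1\otimes A')=g(A)\otimes g(A'),
\end{equation}
as one checks in each degree using \eqref{eq:dense}.

We use Bernstein's inequality \cite[Chapter 11]{Boas}: if an entire function $u$ has exponential type at most $L$ and $|u|\le M$ on $\R$, then $|u'(0)|\le LM$. In the proof below it bounds a commutator, in the spirit of Connes' distance formula \cite{Connes}.

\begin{lem}\label{lem:bernstein}
Let $A:V\to\mathfrak u(m)$ be bounded and linear. Let $f$ be a continuous real function on the unitary group $U=U(m)$ such that
\begin{equation}\label{eq:lip}
|f(xe^{A(v)})-f(x)|\le\|v\|\qquad(x\in U,\ v\in V).
\end{equation}
Then $|f(g(A))-f(\mathrm{Id})|\le L$.
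\end{lem}

\begin{proof}
Give $U$ its Haar probability measure. In this proof, a polynomial on $U$ means a polynomial in the matrix entries and their conjugates. Let $\chi_j$ be $(m+\operatorname{Re}\operatorname{tr}x)^j$, normalised to have integral $1$. The functions $x\mapsto\int\chi_j(y)f(y^{-1}x)\,\dd y$ are real polynomials, satisfy \eqref{eq:lip}, and converge uniformly to $f$. So we may assume that $f$ is a polynomial.

Put $R_y\alpha(x)=\alpha(xy)$ and $D_v\alpha(x)=\frac{\dd}{\dd t}\big|_{t=0}\alpha(xe^{tA(v)})$. By \eqref{eq:lip}, the functional $\eta_x(v)=D_vf(x)$ has norm at most $1$ for every $x$. Let $E$ be the space of polynomials of degree at most $k$, and let $\Pi$ be the orthogonal projection of $L^2(U)$ onto $E$. The space $E$ is finite-dimensional and invariant under the unitary operators $R_y$. So $\Pi$ commutes with $R_y$, and with $D_v$ on polynomials. Moreover $E$ is spanned by entries of the representations $x\mapsto x^{\otimes i}\otimes\bar x^{\otimes j}$. Therefore \eqref{eq:tensor} gives
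\begin{equation}\label{eq:regular}
g(D|_E)=R_y|_E,\qquad y=g(A).
\end{equation}

Write $M_\varphi$ for multiplication by a function $\varphi$. For $\zeta\in\C$ define bounded operators on $L^2(U)$ by
\[
B_\zeta(v)=D_v\Pi+\mathrm i\zeta M_{D_vf}.
\]
The map $B_\zeta$ has finite rank, since it factors through $A$. Fix $\alpha,\beta\in E$ and consider the entire function
\[
u(\zeta)=\langle g(B_\zeta)\alpha,\beta\rangle .
\]
For real $\zeta$ the operators $B_\zeta(v)$ are skew-adjoint, so $|u(\zeta)|\le\|\alpha\|_2\|\beta\|_2$.

We next bound the type of $u$. Write $D_v\Pi=\sum_j\xi_j(v)T_j$, a finite sum with $\|\xi_j\|\le1$ and each $T_j$ bounded on $C(U)$. Let $C$ be the sum of the norms of the $T_j$ on $C(U)$. Let $\iota_\xi$ denote contraction with $\xi$ in the first factor. For an algebraic tensor $a$ of degree $n$ and $x\in U$,
\[
\big(B_\zeta^{(n)}(a)\alpha\big)(x)=\sum_j\big(T_jB_\zeta^{(n-1)}(\iota_{\xi_j}a)\alpha\big)(x)+\mathrm i\zeta\big(B_\zeta^{(n-1)}(\iota_{\eta_x}a)\alpha\big)(x).
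\]
Since $\|\iota_\xi a\|_\inj\le\|\xi\|\|a\|_\inj$, induction gives
\[
\|B_\zeta^{(n)}(a)\alpha\|_\infty\le(C+|\zeta|)^n\|a\|_\inj\|\alpha\|_\infty .
\]
By continuity this holds for $a=g_n$. So $u$ has exponential type at most $L$, whatever the size of $C$. Bernstein's inequality gives $|u'(0)|\le L\|\alpha\|_2\|\beta\|_2$.

It remains to compute $u'(0)$. Let $Q=\Pi M_f|_E$. The Leibniz rule gives $\Pi M_{D_vf}=[D_v,Q]$ on $E$. Hence the derivative at $\zeta=0$ of $\Pi B_\zeta(v_1)\cdots B_\zeta(v_n)|_E$ is
\[
\mathrm i\sum_{j=1}^nD_{v_1}\cdots D_{v_{j-1}}[D_{v_j},Q]D_{v_{j+1}}\cdots D_{v_n}=\mathrm i\,[D_{v_1}\cdots D_{v_n},Q].
\]
By \eqref{eq:regular},
\[
u'(0)=\mathrm i\langle[R_y,Q]\alpha,\beta\rangle=\mathrm i\langle(R_yf-f)R_y\alpha,\beta\rangle .
\]
As $k$ is arbitrary, $\alpha$ and $\beta$ range over a dense subspace of $L^2(U)$. So multiplication by $R_yf-f$ has norm at most $L$, that is, $\|R_yf-f\|_\infty\le L$. Evaluate at the identity.
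\end{proof}

\begin{lem}\label{lem:approx}
For every bounded linear $A:V\to\mathfrak u(m)$ and every $\delta>0$ there is a piecewise linear path $\gamma$ in $V$ with $|\gamma|\le L+\delta$ and $\|S(\gamma)(A)-g(A)\|\le\delta(L+\delta)$.
\end{lem}

\begin{proof}
Define $f(x)=\inf_\gamma\{|\gamma|+\delta^{-1}\|x-S(\gamma)(A)\|\}$, where $\gamma$ ranges over piecewise linear paths and the norm is the operator norm. Then $f$ is continuous and $f(\mathrm{Id})=0$. Appending the segment $v$ to $\gamma$ shows that $f(xe^{A(v)})\le f(x)+\|v\|$. Using also $-v$, we obtain \eqref{eq:lip}. Lemma \ref{lem:bernstein} gives $f(g(A))\le L$.
\end{proof}

\subsection{One path for all developments}\label{sec:path}

The next proof uses the fact, due in this context to Chevyrev and Lyons \cite{CL}, that unitary developments determine the numbers $g^{\bxi}$. We include the short argument. The compactness step is parallel to that in \cite{LZ}.

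\begin{prop}\label{prop:weak}
There is an $L$-Lipschitz path $\gamma:[0,1]\to V$ with $S(\gamma)^{\bxi}=g^{\bxi}$ for every word $\bxi$.
\end{prop}

\begin{proof}
Let $\mathcal P_c$ be the set of $c$-Lipschitz paths $\gamma:[0,1]\to V^{**}$ with $\gamma_0=0$. By the theorems of Banach--Alaoglu and Tychonoff, it is compact for pointwise weak* convergence. For $\gamma\in\mathcal P_c$ let
\[
S_t^{\bxi}(\gamma)=\int_{0<t_1<\dots<t_n<t}\dd\xi_1(\gamma_{t_1})\cdots\dd\xi_n(\gamma_{t_n}).
\]
Convergence in $\mathcal P_c$ implies uniform convergence of each scalar path $\xi(\gamma)$, with bounded Lipschitz constants. By induction and integration by parts, $S_1^{\bxi}$ is continuous on $\mathcal P_c$. It is bounded by $c^n\prod_i\|\xi_i\|/n!$. So for every bounded linear $A:V\to\mathfrak u(m)$, the series defining $S(\gamma)(A)$ makes sense and is continuous on $\mathcal P_c$.

Let $Z_A$ be the closed set of $\gamma\in\mathcal P_L$ with $S(\gamma)(A)=g(A)$. Run the paths of Lemma \ref{lem:approx} from $0$ at constant speed. Any cluster point of these paths in $\mathcal P_{L+1}$, as $\delta\to0$, lies in $Z_A$. So $Z_A$ is not empty. Since $Z_A\cap Z_{A'}=Z_{A\oplus A'}$, compactness gives a path $\gamma$ that lies in every $Z_A$.

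Given a word $\bxi$ of length $n$, take $A=\sum_{j=1}^n\xi_j(\cdot)A_j$. Both $S(\gamma)(A)$ and $g(A)$ are entire functions of the complex $(n+1)\times(n+1)$ matrices $A_1,\dots,A_n$. They agree when these matrices are skew-Hermitian, and hence always. Let $A_j$ be the matrix unit $E_{j,j+1}$ and compare the $(1,n+1)$ entries. This gives $S_1^{\bxi}(\gamma)=g^{\bxi}$.

It remains to show that $\gamma$ takes values in $V$. We may assume $L>0$. The functions $t\mapsto S_t^{\bxi}(\gamma)$, including the constant $1$ for the empty word, span an algebra by the shuffle identity. Suppose that they all take the same values at two times $s<t$. By Chen's identity, cutting $[s,t]$ out of $\gamma$ changes none of the numbers $S_1^{\bxi}(\gamma)$. Then $n!\|g_n\|_\inj\le(L(1-t+s))^n$ for all $n$, contrary to the definition of $L$. So the algebra separates points, and it is dense in $C([0,1])$.

The integral $\int_0^1S_t^{\bxi}(\gamma)\,\dd\gamma_t\in V^{**}$ takes the value $g^{(\xi_1,\dots,\xi_n,\xi)}$ on each $\xi\in V^*$. It therefore equals $(\xi_1\otimes\dots\otimes\xi_n\otimes\mathrm{id})(g_{n+1})$, which lies in $V$. Since $V$ is closed in $V^{**}$, we get $\int\varphi\,\dd\gamma\in V$ for every continuous $\varphi$. Approximating the indicator of $[0,t]$ in $L^1$ gives $\gamma_t\in V$.
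\end{proof}

\subsection{Series that no word detects}\label{sec:kernel}

If $\|\cdot\|_\inj$ is a norm on each $V^{\otimes n}$, as it is in finite dimensions, Proposition \ref{prop:weak} already gives $S(\gamma)=g$. Without the approximation property this can fail to be a norm, and we need one more lemma. Its proof adapts Grothendieck's use of Fredholm determinants and Hadamard's inequality for nuclear operators of order $2/3$ \cite{Gro}.

\begin{lem}\label{lem:kernel}
Let $h\in\G$ satisfy $\ell(h)<\infty$ and $h^{\bxi}=0$ for every non-empty word $\bxi$. Then $h=\one$.
\end{lem}

\begin{proof}
After replacing $h_n$ by $\lambda^nh_n$ for a small $\lambda>0$, we may assume that $n!\|h_n\|\le1$ for all $n$. Fix $m\ge1$. For $0\le j\le m$, let $(\mathrm H_j)$ be the statement that
\[
(\xi_1\otimes\dots\otimes\xi_j\otimes\varphi)(h_m)=0\quad\text{for all }\xi_i\in V^*\text{ and }\varphi\in(V^{\otimes(m-j)})^* .
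\]
We are given $(\mathrm H_m)$, and $(\mathrm H_0)$ says that $h_m=0$. Assume $(\mathrm H_j)$ for some $j\ge1$. Let $f=\xi_1\otimes\dots\otimes\xi_{j-1}\otimes\varphi$ be a functional on $V^{\otimes m}$ with $\|f\|\le1$. We must show that $f(h_m)=0$.

Let $\Omega=[0,1]^m$. For complex $c\in L^1(\Omega^k)$ put
\[
\Lambda(c)=(mk)!\int_{\Omega^k}c(\mathbf t)\,f^{\otimes k}(P_{\mathbf t}h_{mk})\,\dd\mathbf t .
\]
For real $c$ this is $f^{\otimes k}(P_ch_{mk})$. We have $|\Lambda(c)|\le\|c\|_{L^1}$, and $\Lambda(c)$ does not change when the $k$ arguments of $c$ are permuted.

Let $\mathcal F$ be the $\ell^1$-sum, over $k\ge0$, of the spaces of symmetric functions in $L^1(\Omega^k)$. With the symmetrised tensor product, $\mathcal F$ is a commutative unital Banach algebra generated by $L^1(\Omega)$. Each of its characters is therefore of the form $c\mapsto\int c\,Y^{\otimes k}$ with $\|Y\|_{L^\infty(\Omega)}\le1$. If $c\in L^1(\Omega^k)$ is a real symmetric order function, then \eqref{eq:shuffle} gives $\Lambda(c)^i=\Lambda(c^i)$ for its powers in $\mathcal F$. By the spectral radius formula,
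\begin{equation}\label{eq:spectral}
|\Lambda(c)|\le\lim_{i\to\infty}\|c^i\|^{1/i}\le\sup_{\|Y\|_\infty\le1}\Big|\int_{\Omega^k}c\,Y^{\otimes k}\Big| .
\end{equation}

Write a point of $\Omega$ as $(s,u)$, where $s$ is its $j$-th coordinate and $u$ lists the others. Let $\chi$ be the indicator of $\Delta_m$. We apply \eqref{eq:spectral} to the symmetric order function
\[
c\big((s_1,u_1),\dots,(s_k,u_k)\big)=\det\big[\chi(s_a,u_b)\big]_{a,b\le k}=\sum_\sigma\operatorname{sgn}(\sigma)\prod_b\chi(s_{\sigma(b)},u_b).
\]

We first compute $\Lambda(c)$. By \eqref{eq:order} and \eqref{eq:dense}, the term indexed by $\sigma$ contributes $\operatorname{sgn}(\sigma)f^{\otimes k}(\hat\sigma h_m^{\otimes k})$. Here $\hat\sigma$ moves the $j$-th factor of the $b$-th copy of $h_m$ to the $j$-th place in block $\sigma(b)$, for each $b$. Suppose that $\sigma(b)\ne b$ for some $b$, and replace all the other copies of $h_m$ by elementary tensors. The resulting functional of the $b$-th copy is a multiple of
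\[
\xi_1\otimes\dots\otimes\xi_{j-1}\otimes\varphi(\,\cdot\otimes v')\otimes\varphi(v\otimes\cdot\,)
\]
for some $v\in V$ and $v'\in V^{\otimes(m-j)}$. It vanishes on $h_m$ by $(\mathrm H_j)$. By multilinearity and continuity, the term indexed by $\sigma$ is zero. Only the identity contributes, so $\Lambda(c)=f(h_m)^k$.

We now bound the right side of \eqref{eq:spectral}. Averaging over permutations of $s_1,\dots,s_k$ gives
\[
\int c\,Y^{\otimes k}=\frac1{k!}\int_{\Omega^k}\det\big[\chi(s_a,u_b)\big]\det\big[Y(s_a,u_b)\big].
\]
By Hadamard's inequality, the second determinant has modulus at most $k^{k/2}$. In the first, order the rows by increasing $s_a$. The ones in each column are then consecutive. Subtracting from each row the one before it leaves at most two non-zero entries, each $\pm1$, in every column. So this determinant has modulus at most $2^{k/2}$. Altogether,
\[
|f(h_m)|^k\le\frac{(2k)^{k/2}}{k!}\qquad\text{for every }k .
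\]
Taking $k$-th roots and letting $k\to\infty$ gives $f(h_m)=0$.
\end{proof}

\subsection{The range and the length formula}

\begin{proof}[Proof of Theorem \ref{thm:range}]
If $g=S(\gamma)$, then $\ell(g)\le|\gamma|$. Conversely, let $\ell(g)<\infty$, take $\gamma$ from Proposition \ref{prop:weak}, and put $h=gS(\gamma)^{-1}$. By \eqref{eq:reasonable} and the binomial theorem, $\ell(h)<\infty$. The value of a word on a product of two series is determined by the values of words on the two factors. So $h^{\bxi}=(S(\gamma)S(\gamma)^{-1})^{\bxi}=0$ for every non-empty $\bxi$. Lemma \ref{lem:kernel} gives $g=S(\gamma)$. Finally $|\gamma|\le L\le\ell(g)$, so $\gamma$ has the least possible length, namely $\ell(g)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:length}]
We may assume $X_0=\one$. Suppose first that the reduced path has finite length. By the uniqueness in the extension theorem with $p=1$, it is the signature path of its first level. Hence $\ell(g)<\infty$.

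Suppose now that $\ell(g)<\infty$. Let $\gamma$ be a path of length $\ell(g)$ with signature $g$, run at constant speed, and put $Y_t=S(\gamma)_{0,t}$. Unless $\gamma$ is constant, $Y$ is injective, since otherwise we could cut out a piece and obtain a shorter path with signature $g$. By Corollary \ref{cor:same}, $Y$ is the reduced path of $X$. Its length is $|\gamma|=\ell(g)$.
\end{proof}

\section{Slower decay does not control the path}

Fix linearly independent unit vectors $a,b\in V$. The series $e^{ra}e^{\delta b}e^{-ra}$ is the signature of a reduced path of length $2|r|+\delta$. Yet each of its levels of positive degree tends to zero with $\delta$. Both examples are infinite products of such series.

\subsection{Products of thin excursions}

Let $s_1,s_2,\dots$ be distinct points that are dense in $(0,1)$, and let $r_1,r_2,\dots$ be real numbers. Given $\delta_k>0$, let $g^{[K]}$ be the product of the series $e^{r_ka}e^{\delta_kb}e^{-r_ka}$ for $k\le K$, arranged in order of increasing $s_k$. Put $g^{[0]}=\one$.

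\begin{lem}\label{lem:thin}
Let $\omega_n\to\infty$. One can choose $\delta_k\in(0,2^{-k}]$ so that $g^{[K]}$ converges levelwise to a series $g\in\G$ with $n!\|g_n\|\le\omega_n^n$ for all large $n$.
\end{lem}

\begin{proof}
For any such $\delta_k$, the series $g^{[K]}$ is the signature of a path of length at most $L_K=\sum_{k\le K}(2|r_k|+1)$. Choose $n_1<n_2<\cdots$ with $\omega_n\ge L_K+1$ for all $n\ge n_K$. As $\delta_K\to0$, the series $g^{[K]}$ tends levelwise to $g^{[K-1]}$. So we can choose the $\delta_K$ in turn such that
\[
n!\,\|g^{[K]}_n-g^{[K-1]}_n\|\le2^{-K}\qquad(n<n_K).
\]
Then the limit $g$ exists. For $n_K\le n<n_{K+1}$ we have $n!\|g_n\|\le L_K^n+1\le\omega_n^n$.
\end{proof}

\subsection{The two examples}

\begin{proof}[Proof of Theorem \ref{thm:slow}(i)]
Apply Lemma \ref{lem:thin} with $r_k=k$. Choose $\xi,\eta\in V^*$ with $\xi(a)=\eta(b)=1$ and $\xi(b)=\eta(a)=0$. Let $C=\max(\|\xi\|,\|\eta\|)$. For $h\in\G$ consider the power series
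\[
E_\lambda(h)=\sum_{n\ge0}\lambda^n(\xi^{\otimes n}\otimes\eta)(h_{n+1}).
\]
Since $\xi^{\otimes n}(h_n)=\xi(h_1)^n/n!$, we have the identity of power series
\begin{equation}\label{eq:cocycle}
E_\lambda(hh')=E_\lambda(h)+e^{\lambda\xi(h_1)}E_\lambda(h').
\end{equation}
It gives $E_\lambda(g^{[K]})=\sum_{k\le K}\delta_ke^{\lambda k}$. The coefficients increase with $K$. So $E_\lambda(g)\ge\delta_ke^{\lambda k}$ for every $k$ and every $\lambda>0$.

Let $X$ be a continuous path in $\Gp$ from $\one$ to $g$. Put $R=\max_t|\xi(\pi_1X_t)|$ and $N=N(X([0,T]),\eps)$. Among the chains of points in $X([0,T])$ from $\one$ to $g$ with steps at most $\eps$, take a shortest one. It has at most two points in any set of diameter at most $\eps$, and hence at most $2N$ steps. Let $\lambda=1/(2C\eps)$. If $d(\one,h')\le\eps$, then $E_\lambda(h')$ converges absolutely and $|E_\lambda(h')|\le2C\eps$. Summing \eqref{eq:cocycle} along the chain gives
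\[
\delta_ke^{\lambda k}\le E_\lambda(g)\le4C\eps Ne^{\lambda R}.
\]
Hence $\liminf_{\eps\to0}\eps\log N\ge(k-R)/(2C)$ for every $k$. So $X$ is not subexponential.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:slow}(ii)]
Let $w:[0,1]\to\R$ be continuous, with $w_0=w_1=0$, finite $p$-variation, and infinite $q$-variation for all $q<p$. For instance, take tents of heights $(k\log^2(k+1))^{-1/p}$ on successive disjoint intervals. Apply Lemma \ref{lem:thin} with $r_k=w_{s_k}$, and put $T=\sum_k\delta_k$. The intervals
\[
J_k=\Big[\sum_{i:\,s_i<s_k}\delta_i,\ \sum_{i:\,s_i\le s_k}\delta_i\Big]
\]
are disjoint and cover almost all of $[0,T]$. Since the $s_k$ are dense, there is a continuous non-decreasing surjection $\sigma:[0,T]\to[0,1]$ that equals $s_k$ on $J_k$.

Let $X$ be the path of Example \ref{ex:graph} for the function $w\circ\sigma$. It has finite $p$-variation, so it is the signature path of a weakly geometric $p$-rough path. Its first level is $w_{\sigma(t)}a+tb$. This is injective, so $X$ is reduced, and it has infinite $q$-variation for all $q<p$.

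Finally, take $s=0$ and $t=T$ in \eqref{eq:graph}, and restrict each variable of integration to $J_1\cup\dots\cup J_K$. The result is the corresponding coefficient of $g^{[K]}$. Dominated convergence gives $X_T=g$.
\end{proof}

\end{document}
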